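\documentclass{amsart}
\usepackage{amsmath,amssymb}
\usepackage{tikz}

\def\RR{{\mathbb R}}

\theoremstyle{definition}
\newtheorem{definition}{Definition}[section]
\newtheorem{example}[definition]{Example}
\theoremstyle{plain}
\newtheorem{theorem}[definition]{Theorem}
\newtheorem{lemma}[definition]{Lemma}
\newtheorem{proposition}[definition]{Proposition}
\newtheorem*{conjecture*}{Conjecture}
\newtheorem{question}{Question}

\begin{document}

\title[Vertex Connectivity of Association Schemes]{Vertex Connectivity and Symmetrized Embeddings\\ of Association Schemes}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Brouwer conjectured in 1996 that the vertex connectivity of a connected color class in an association scheme equals its valency. This was known for distance-regular graphs and for schemes that come from groups. We prove the conjecture and extend it to all coherent configurations. For symmetric schemes we also settle the case of equality: every minimum disconnecting set is the neighborhood of a vertex, unless the graph is a blow-up of a cycle or of the cuboctahedron. A connected union of classes of valency $k$ has connectivity at least $2(k+1)/3$, and the conjecture remains true for directed classes of commutative schemes. The proofs rest on a symmetrized embedding that exists even when the graph has no automorphisms.
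\end{abstract}

\maketitle

\section{Introduction}

\subsection{Introduction.}
Let $G=(V,E)$ be a finite connected graph on $n\geq 2$ vertices. Its \textbf{vertex connectivity} $\kappa$ is the smallest number of vertices whose removal disconnects it, with $\kappa=n-1$ for the complete graph. Removing the neighbors of a vertex isolates it, so
$$ \kappa \leq \min_{v \in V} \deg(v).$$
Mader \cite{mader} and Watkins \cite{watkins} showed that equality holds when $G$ is edge-transitive. Their argument takes a smallest piece that can be cut off and compares it to its images under automorphisms. Many highly regular graphs have no nontrivial automorphisms at all, and one would like to know whether regularity alone is enough.

\subsection{Association Schemes.}
A \textbf{coherent configuration} on $V$ is a partition of $V\times V$ into nonempty \emph{classes} $R_i$ such that
\begin{enumerate}
\item the diagonal is a union of classes,
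\item the transpose of each class $R_i$ is a class $R_{i^*}$, and
\item for $(x,z)\in R_\ell$, the number $p_{ij}^\ell$ of vertices $y$ with $(x,y)\in R_i$ and $(y,z)\in R_j$ depends only on $i,j,\ell$.
\end{enumerate}
It is an \textbf{association scheme} if the diagonal is a single class $R_0$. A scheme is \emph{symmetric} if $i^*=i$ for all $i$, \emph{commutative} if $p_{ij}^\ell=p_{ji}^\ell$ for all $i,j,\ell$, and \emph{primitive} if every $R_i$ with $i\neq0$ is strongly connected. A \textbf{color class} is an undirected graph with edge set $R_e\cup R_{e^*}$ for one non-diagonal class $R_e$.

The orbits of a permutation group on pairs form a coherent configuration, so every edge-transitive graph is a color class. So is every distance-regular graph, with pairs classified by their distance. In an association scheme, color classes are regular.

\begin{conjecture*}[Brouwer \cite{brouwer}]
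A connected color class of valency $k$ in an association scheme has vertex connectivity $k$.
\end{conjecture*}

\subsection{Known Results.}
The conjecture strengthens a 1981 conjecture of Godsil \cite{godsil} about edge connectivity. The edge version was proved for distance-regular graphs by Brouwer--Haemers \cite{bh} and, in a recent preprint, in general by Sun--Yang--Xu \cite{syx}.

The vertex version was proved for strongly regular graphs by Brouwer--Mesner \cite{bm} and for distance-regular graphs by Brouwer--Koolen \cite{bk}. Both papers also show that, for $k\geq3$, the only disconnecting sets of size $k$ are neighborhoods. Evdokimov--Ponomarenko \cite{ep} proved the conjecture under an additional closure hypothesis, which holds for schemes that come from groups. Meng \cite{meng} determined the vertex- and edge-transitive graphs that have a minimum disconnecting set other than a neighborhood.

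Much less is known for arbitrary schemes. Kodalen--Martin \cite{km} described what happens when a vertex is deleted together with its neighbors, and gave lower bounds in diameter two. They also showed that in symmetric schemes only polygons can be disconnected by two vertices; see Kiefer--Neuen \cite{kn} for the non-symmetric case. We are not aware of an earlier lower bound for all schemes that grows with $k$.

\subsection{Main Results.}
Our starting point is the work of Gouveia--Steinerberger--Thomas \cite{gst} on a different question, whether edge weights can improve the extreme Laplacian eigenvalues of a graph. They symmetrize a vector over a group, which gives an embedding whose inner products are sums over orbits. They also show that the adjacency algebra of a $1$-walk regular graph supplies equally good embeddings with no group present. In \S 2 we combine these two constructions and apply them to a pair of sets. The result is a quadratic inequality (Proposition~\ref{prop:ineq}).

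In \S 3 we show that the two sides of a minimum separation satisfy the opposite inequality. The resulting equality proves Brouwer's conjecture. More generally, \emph{the connectivity of a connected color class in any coherent configuration equals its minimum degree} (Theorem~\ref{thm:main}).

\S 4 treats connected unions of classes in an association scheme. They satisfy the bound $\kappa\geq 2(k+1)/3$ that Mader and Watkins proved for vertex-transitive graphs, and $\kappa=k$ if the scheme is primitive (Theorem~\ref{thm:union}).

\S 5 determines all color classes of symmetric schemes that have a minimum disconnecting set other than a neighborhood (Theorem~\ref{thm:class}). The list agrees with Meng's, and the theorems of \cite{bm,bk} are special cases.

\S 6 proves the directed version of the conjecture for commutative schemes (Theorem~\ref{thm:directed}). In \S 7 we compare the argument with the classical one and record two cases that it does not reach.

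\subsection{Exceptional Examples.}
A \emph{blow-up} of a graph replaces every vertex by $m\geq1$ pairwise non-adjacent copies and every edge by a complete bipartite graph. A blow-up of a color class of a symmetric scheme is again one: lift the non-diagonal classes and add a class for distinct copies of the same vertex. The exceptions in Theorem~\ref{thm:class} are the blow-ups of the following graphs.
\begin{enumerate}
\item The cycle $C_\ell$ with $\ell\geq6$. It is disconnected by two vertices at distance three.
\item The \emph{cuboctahedron}, the line graph of the cube. Its vertices are the twelve permutations of $(\pm1,\pm1,0)$. Inner products define a symmetric scheme, and edges correspond to inner product $1$. The valency is $4$, and the four vertices with last coordinate $0$ separate two squares (Figure~\ref{fig:cubo}).
\end{enumerate}

\begin{figure}[h!]
\centering
\begin{tikzpicture}
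\foreach \a in {0,90,180,270}{
 \draw (\a+45:0.6) -- (\a+135:0.6);
 \draw (\a+45:2) -- (\a+135:2);
 \draw (\a-45:0.6) -- (\a:0.95) -- (\a+45:0.6);
 \draw (\a-45:2) -- (\a:0.95) -- (\a+45:2);}
\foreach \a in {0,90,180,270}{
 \fill (\a+45:0.6) circle (2.2pt);
 \fill (\a+45:2) circle (2.2pt);
 \draw[fill=white] (\a:0.95) circle (2.8pt);}
\end{tikzpicture}
\caption{The cuboctahedron. The white vertices form a minimum disconnecting set that is not a neighborhood.}
\label{fig:cubo}
\end{figure}

\section{Symmetrized Embeddings}

\subsection{Setup.}
Fix a coherent configuration on $V$. For $f,g:V\to\RR$ put
$$ [f,g]_i=\sum_{(x,y)\in R_i} f(x)g(y).$$
We identify sets with their indicator functions, so that $[A,B]_i=|R_i\cap(A\times B)|$. The \emph{adjacency algebra} $\mathcal A$ consists of the real $V\times V$ matrices that are constant on each class. By the three axioms, it contains the identity and is closed under transposition and multiplication.

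\begin{definition}
A \textbf{symmetrized embedding} of $(f,g)$ consists of vectors $\xi_x,\eta_x$, for $x\in V$, in a Euclidean space such that, whenever $(x,y)\in R_i$,
\begin{equation}\label{eq:gram}
\begin{pmatrix}\langle \xi_x,\xi_y\rangle&\langle \xi_x,\eta_y\rangle\\ \langle \eta_x,\xi_y\rangle&\langle \eta_x,\eta_y\rangle\end{pmatrix}
=\frac{1}{|R_i|}\begin{pmatrix}[f,f]_i&[f,g]_i\\ {[g,f]_i}&[g,g]_i\end{pmatrix}.
\end{equation}
\end{definition}

\begin{example}
If the classes are the orbits of a group $\Psi$, one can take
$$\xi_x=|\Psi|^{-1/2}\,(f(\sigma x))_{\sigma\in\Psi},\qquad \eta_x=|\Psi|^{-1/2}\,(g(\sigma x))_{\sigma\in\Psi}.$$
When $f$ is an eigenvector, $\xi$ is the embedding of \cite[\S 4]{gst} up to scaling. \qed
\end{example}

The group can be dispensed with. This is a standard positivity property of matrix algebras, which also underlies Delsarte's inequalities \cite{delsarte}.

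\begin{lemma}\label{lem:embed}
Every pair $(f,g)$ has a symmetrized embedding.
\end{lemma}

\begin{proof}
Let $z\in\RR^{2n}$ be the concatenation of $f$ and $g$, and let $\mathcal A_2$ be the algebra of $2\times2$ block matrices with blocks in $\mathcal A$. Let $Y$ be the orthogonal projection of $zz^\top$ onto $\mathcal A_2$ in the trace inner product. This projection averages each block over each class, so the entries of $Y$ are the right-hand sides of \eqref{eq:gram}. Since $\mathcal A_2$ is closed under transposition, $Y$ is symmetric.

Let $N$ be the spectral projector of $Y$ for its negative eigenvalues. It is a polynomial in $Y$ and hence lies in $\mathcal A_2$. Therefore $\operatorname{tr}(YN)=\operatorname{tr}(zz^\top N)\geq0$, which forces $N=0$. Thus $Y$ is positive semidefinite and is a Gram matrix.
\end{proof}

\subsection{An application: an inequality for pairs of sets.}

\begin{proposition}\label{prop:ineq}
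For all $A,B\subseteq V$,
$$ \sum_i \frac{[A,B]_i\,[B,A]_i}{|R_i|}\ \leq\ \sum_i \frac{[A,A]_i\,[B,B]_i}{|R_i|}.$$
\end{proposition}

\begin{proof}
Take a symmetrized embedding of $(A,B)$. By \eqref{eq:gram}, the right-hand side minus the left-hand side equals
$$\sum_{x,y\in V}\Big(\langle \xi_x,\xi_y\rangle\langle \eta_x,\eta_y\rangle-\langle \xi_x,\eta_y\rangle\langle \eta_x,\xi_y\rangle\Big)
=\frac12\Big\|\sum_{x\in V}\big(\xi_x\otimes \eta_x-\eta_x\otimes \xi_x\big)\Big\|^2,$$
which is non-negative.
\end{proof}

\begin{example}
In a symmetric scheme with primitive idempotents $E_j$ of rank $m_j$, the Gram matrix of $\xi$ is $\sum_j m_j^{-1}\|E_jf\|^2E_j$. So $\xi$ is a direct sum of rescaled canonical embeddings, as in \cite[\S 3]{gst}, one for each common eigenspace. For the indicator functions $f,g$ of $A,B$, the gap in Proposition~\ref{prop:ineq} is
$$\sum_j \frac{\|E_jf\|^2\,\|E_jg\|^2-\langle E_jf,E_jg\rangle^2}{m_j},$$
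and the proposition is the Cauchy--Schwarz inequality in each eigenspace. \qed
\end{example}

\section{Color Classes}

\subsection{Separations.}
In this section $G$ is a connected, non-complete, undirected graph whose edge set is a union of classes of a coherent configuration. We write $N(x)$ for the set of neighbors of $x$. For $F\subseteq V$, let $N[F]$ consist of $F$ and all its neighbors, and put $\partial F=N[F]\setminus F$. Then
$$\kappa=\min\{|\partial F| : F\neq\emptyset,\ N[F]\neq V\}.$$
A set attaining this minimum is a \textbf{fragment}, and a fragment of smallest size is an \textbf{atom}. A fragment $A$ determines a \textbf{minimum separation} $(A,S,B)$, where $S=\partial A$ and $B=V\setminus N[A]$. Every vertex of $S$ has a neighbor in $B$, since otherwise $|\partial B|<\kappa$. Hence $(B,S,A)$ is also a minimum separation.

The diagonal classes partition $V$ into \emph{fibers}, and we write $n(u)$ for the size of the fiber of $u$. Put $R_i(u)=\{x:(u,x)\in R_i\}$. The axioms imply that $R_i(u)$ is nonempty exactly for the vertices $u$ of one fiber, and that it has the same size $k_i$ for all of them. For such $u$ we have $|R_i|=n(u)k_i$.

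\subsection{Moving a Separation.}
Fix a minimum separation $(A,S,B)$, and vertices $u\in A$ and $v\in B$ in the same fiber. An automorphism taking $v$ to $u$ would produce a second separation, with $u$ in the image of $B$. The following functions stand in for the images of $A$ and $B$.

\begin{definition}\label{def:move}
For $x\in R_i(u)$, let
$$\alpha_{uv}(x)=\frac{|R_i(v)\cap A|}{k_i},\qquad \beta_{uv}(x)=\frac{|R_i(v)\cap B|}{k_i}.$$
We drop the subscripts when $u$ and $v$ are fixed.
\end{definition}

\begin{lemma}\label{lem:move}
We have $\beta(u)=1$ and $\sum_{x\in V}\alpha(x)=|A|$. If $x$ and $y$ are equal or adjacent, then $\alpha(x)+\beta(y)\leq1$.
\end{lemma}

\begin{proof}
The first two statements and the case $x=y$ follow from the definition. Let $x\in R_i(u)$ and $y\in R_j(u)$ be adjacent, with $(x,y)\in R_e$. Consider the pairs
$$(x',y')\in R_e\quad\text{with}\quad x'\in R_i(v),\ y'\in R_j(v).$$
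Each $x'\in R_i(v)$ occurs in $p_{je^*}^i$ of them and each $y'\in R_j(v)$ in $p_{ie}^j$ of them. The triple $u,x,y$ shows that both numbers are positive. For a uniformly random pair, $x'$ is therefore uniform on $R_i(v)$ and $y'$ is uniform on $R_j(v)$. So the events $x'\in A$ and $y'\in B$ have probabilities $\alpha(x)$ and $\beta(y)$. They are disjoint because $x'$ and $y'$ are adjacent.
\end{proof}

All of our theorems are derived from the next statement.

\begin{proposition}\label{prop:key}
Let $(A,S,B)$ be a minimum separation, and let $u\in A$ and $v\in B$ lie in the same fiber.
\begin{enumerate}
\item[(a)] For every $0\leq t<1$, the set $F_t=\{y\in A:\beta(y)>t\}$ is a fragment.
\item[(b)] For every $x\in A\cup S$, we have $1-\alpha(x)=\max\{\beta(y):y\in N[x]\cap A\}$.
\end{enumerate}
In particular, if $A$ is an atom, then $\beta=1$ on $A$ and $\alpha=0$ on $A\cup S$.
\end{proposition}

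\begin{proof}
Each $F_t$ contains $u$, and $N[F_t]\subseteq A\cup S$ misses $B$. Hence
\begin{equation}\label{eq:lower}
|\partial F_t|\geq\kappa .
\end{equation}
A vertex $x\in A\cup S$ lies in $N[F_t]$ exactly when the maximum in (b) exceeds $t$. Lemma~\ref{lem:move} then gives
\begin{equation}\label{eq:upper}
\int_0^1|N[F_t]|\,dt=\sum_{x\in A\cup S}\ \max_{y\in N[x]\cap A}\beta(y)\leq\sum_{x\in A\cup S}(1-\alpha(x))=\kappa+\sum_{x\in B}\alpha(x).
\end{equation}
Since $\int_0^1|F_t|\,dt=\sum_{x\in A}\beta(x)$, the two inequalities combine to
\begin{equation}\label{eq:delta}
\Delta(u,v):=\sum_{x\in B}\alpha_{uv}(x)-\sum_{x\in A}\beta_{uv}(x)\ \geq\ \int_0^1\big(|\partial F_t|-\kappa\big)\,dt\ \geq\ 0.
\end{equation}
Grouping the vertices $x$ by the class of $(u,x)$, we find
$$\frac{\Delta(u,v)}{n(u)}=\sum_i\frac{|R_i(u)\cap B|\,|R_i(v)\cap A|-|R_i(u)\cap A|\,|R_i(v)\cap B|}{|R_i|}.$$
The right-hand side vanishes if $u$ and $v$ lie in different fibers. Summing over all $u\in A$ and $v\in B$ in a common fiber therefore yields
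\begin{equation}\label{eq:sum}
\sum_{u,v}\frac{\Delta(u,v)}{n(u)}=\sum_i\frac{[A,B]_i[B,A]_i-[A,A]_i[B,B]_i}{|R_i|}\leq0,
\end{equation}
by Proposition~\ref{prop:ineq}. So every $\Delta(u,v)$ is zero, and both inequalities in \eqref{eq:delta} are equalities.

Equality in \eqref{eq:upper} holds term by term, which is (b). Equality in \eqref{eq:lower} holds for almost every $t$. Each set $F_t$ occurs on an interval of positive length, so it holds for every $t$, which is (a). If $A$ is an atom, then (a) forces $F_t=A$ for all $t$. Thus $\beta=1$ on $A$, and (b) gives $\alpha=0$ on $A\cup S$.
\end{proof}

\subsection{Brouwer's Conjecture.}

\begin{theorem}\label{thm:main}
The vertex connectivity of a connected color class in a coherent configuration equals its minimum degree. In particular, Brouwer's conjecture is true.
\end{theorem}

\begin{proof}
We may assume that $G$ is not complete. Let $(A,S,B)$ be a minimum separation in which $A$ is an atom. Choose an edge $(v,w)$ with $v\in B$ and $w\in S$, and let $R_e$ be its class.

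Suppose that $A$ contains an edge. Since $G$ is a color class, we can write this edge as $(u,x)\in R_e$. Then $u$ and $v$ lie in the same fiber, and
$$\beta_{uv}(x)=\frac{|R_e(v)\cap B|}{k_e}<1$$
because $w\notin B$. This contradicts Proposition~\ref{prop:key}. So $A$ contains no edge, and any $u\in A$ has $N(u)\subseteq S$. Hence $\kappa\geq\deg(u)$.
\end{proof}

Edge connectivity lies between $\kappa$ and the minimum degree, so Godsil's conjecture follows as well. Configurations with two fibers cover irregular examples such as distance-biregular graphs.

\section{Unions of Classes}

A union of classes in an association scheme is the combinatorial analogue of a vertex-transitive graph. Here $\kappa$ can be smaller than the valency. If every vertex of $C_5$ is replaced by a clique of size $m$, and every edge by a complete bipartite graph, then $k=3m-1$ and $\kappa=2m$. This is the worst case. Call an equivalence relation on $V$ a \emph{parabolic} if it is a union of classes, and call its equivalence classes \emph{blocks}.

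\begin{theorem}\label{thm:union}
Let $G$ be a connected, non-complete graph of valency $k$ whose edge set is a union of classes of an association scheme. Then every atom is a block of a parabolic, and its boundary is a union of at least two blocks of that parabolic. Consequently
$$\kappa\geq\tfrac23(k+1),$$
and $\kappa=k$ if the scheme is primitive.
\end{theorem}

\begin{proof}
Let $(A,S,B)$ be a minimum separation in which $A$ is an atom. Let $J$ index the classes that meet $B\times A$, and fix $u\in A$. For $j\in J$ there is a $v\in B$ with $\alpha_{uv}>0$ on $R_j(u)$, so $R_j(u)\subseteq B$ by Proposition~\ref{prop:key}. Therefore
$$\bigcup_{j\in J}R_j(u)\ \subseteq\ B\ \subseteq\ \bigcup_{j\in J}R_{j^*}(u).$$
In a scheme $k_j=k_{j^*}$, so both inclusions are equalities.

Whether a vertex of $R_i(u)$ lies in $N[B]$ is now determined by $i$, $J$ and the intersection numbers. Since $A=V\setminus N[B]$, there is a union of classes $T$ with $T(u)=A$ for every $u\in A$. The transpose of $T$ and the composition $T\circ T$ are unions of classes, and a union of classes is determined by its neighborhood at one vertex. Every class in $T$ meets $A\times A$, so $T$ is symmetric. Also $(T\circ T)(u)=A=T(u)$, so $T\circ T=T$. Thus $T$ is a parabolic. The size of $T(x)$ and of its boundary do not depend on $x$, so all blocks of $T$ are atoms.

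The statement that $\beta_{uv}=1$ on $A$ says that $T(v)\subseteq B$ for every $v\in B$. So $B$, and with it $S$, is a union of blocks. The same argument applies to each block of $T$ and produces the same parabolic. If $S$ were a single block, then $\partial S$ would be a union of blocks of total size $\kappa=|S|$, hence a single block. This is impossible, as $\partial S$ meets both $A$ and $B$.

We conclude that $|A|\leq\kappa/2$, and so $k\leq|A|-1+\kappa\leq\frac32\kappa-1$. In a primitive scheme the block $A\neq V$ is a single vertex, and then $\kappa=k$.
\end{proof}

\section{Minimum Disconnecting Sets}

\subsection{Twins.}
In this section $G=(V,R_1)$ is a connected color class of valency $k$ in a symmetric scheme. Two vertices are \emph{twins} if they have the same neighbors. We use the following published result.

\begin{theorem}[Kodalen--Martin \cite{km}]\label{thm:km}
If $G$ is not complete and has no pair of distinct twins, then $G-N[u]$ is connected for every vertex $u$.
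\end{theorem}

Call a minimum separation $(A,S,B)$ \textbf{thick} if both $A$ and $B$ contain an edge. For $w\in A\cup B$ let $s(w)=|N(w)\cap S|$. Put
$$\lambda=p_{11}^1,\qquad b=k-1-\lambda,\qquad I=\{i\neq0,1: p_{11}^i>0\}.$$
Thus $|N(x)\setminus N[y]|=b$ for every edge $xy$, and $I$ indexes the classes at distance two. Counting paths of length two gives $\sum_{i\in I}p_{11}^ik_i=kb$. Since $k\,p_{i1}^1=k_i\,p_{11}^i$, we also have
\begin{equation}\label{eq:extend}
N(y)\cap R_i(x)\neq\emptyset\qquad\text{for every edge $xy$ and every $i\in I$.}
\end{equation}

\subsection{The Structure of a Thick Separation.}

\begin{lemma}\label{lem:two}
Suppose that $G$ has no twins and that $(A,S,B)$ is thick. Then
$$|R_i(v)\cap A|=\frac{k_i\,s(v)}{k}\qquad\text{for all $v\in B$ and $i\in I$.}$$
\end{lemma}

\begin{proof}
Choose an edge $uy$ in $A$ and apply Proposition~\ref{prop:key} to $u$ and $v$. On $N(u)$, the function $\beta$ takes the value $c=1-s(v)/k$.

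We claim that $\beta\leq c$ on $A\setminus\{u\}$. Otherwise $c<1$, and the fragment $F_c$ contains $u$, some other vertex, and no neighbor of $u$. Since $\kappa=k$, its boundary is $N(u)$. Then $F_c\setminus\{u\}$ is a nonempty union of components of $G-N[u]$ that misses $B$. This contradicts Theorem~\ref{thm:km}.

By \eqref{eq:extend} there is a vertex $x\in N(y)\cap R_i(u)$. It lies in $A\cup S$, and $N[x]\cap A$ contains $y$ but not $u$. Proposition~\ref{prop:key}(b) now gives $\alpha(x)=1-c$, which is the assertion.
\end{proof}

\begin{lemma}\label{lem:cliques}
Under the same assumptions, $k=2b$ and $S$ contains no edge. For every $x\in S$, the sets
$$K_x=\{x\}\cup(N(x)\cap A)\qquad\text{and}\qquad K_x'=\{x\}\cup(N(x)\cap B)$$
are cliques of size $b+1=\lambda+2$.
\end{lemma}

\begin{proof}
Let $v\in B$ and count the paths of length two from $v$ to $A$. By Lemma~\ref{lem:two},
$$\sum_{x\in N(v)\cap S}|N(x)\cap A|=\sum_{i\in I}p_{11}^i\,|R_i(v)\cap A|=s(v)\,b.$$
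Each $N(x)\cap A$ is contained in the set $N(x)\setminus N[v]$, which has $b$ elements. Hence
\begin{equation}\label{eq:local}
N(x)\cap A=N(x)\setminus N[v]\qquad\text{for every edge $xv$ with $x\in S$, $v\in B$.}
\end{equation}
The same holds with $A$ and $B$ exchanged. So each $x\in S$ has exactly $b\geq1$ neighbors on either side. The neighbors on one side form a clique and are adjacent to all of $N(x)\cap S$.

It remains to show that the degree $d=k-2b$ of the graph induced on $S$ is zero. Suppose that $x,x'\in S$ are adjacent, and let $C$ be their component in $S$. By the previous paragraph, all vertices of $C$ have the same neighbors outside $S$. So $C$ contains the disjoint sets $N[x']\cap S$ and $N(x)\setminus N[x']$, and
$$|C|\geq d+1+b=\lambda+2.$$
If $b\geq2$, two adjacent vertices of $N(x)\cap B$ have all of $C$ as common neighbors, which is too many. If $b=1$, then $|C|\geq k$ and $C=S$. In that case only one vertex $v\in B$ has neighbors in $S$, and $N(v)=S$. As $G$ is connected, $B=\{v\}$, contradicting thickness.
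\end{proof}

\subsection{The Classification.}

\begin{theorem}\label{thm:class}
Let $G$ be a connected color class of valency $k$ in a symmetric association scheme. Then $G$ has a disconnecting set of size $k$ that is not the neighborhood of a vertex if and only if $G$ is a blow-up of the cuboctahedron or of a cycle $C_\ell$ with $\ell\geq6$.
\end{theorem}

\begin{proof}
The listed graphs have such sets by \S 1.5. Conversely, let $S$ be such a set. It has minimum size by Theorem~\ref{thm:main}, and no component of $G-S$ is a single vertex. So $S$ belongs to a thick separation.

\smallskip
\emph{Removing twins.} Two vertices are twins exactly when they have $k$ common neighbors, so being twins is a parabolic. The quotient by a parabolic is a symmetric scheme whose classes are the images of the $R_i$ \cite[\S 2.4]{bcn}. Hence $G$ is a blow-up of a connected color class without twins. A twin of a vertex of $S$ has neighbors on both sides, so it lies in $S$. Twins outside $S$ have a common neighbor outside $S$, so they lie in the same component. The thick separation therefore descends to the quotient, and we may assume that $G$ has no twins.

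Now choose a thick separation $(A,S,B)$ with $|A|$ as small as possible. Then $|A|\leq|B|$. Also $A$ is connected, since each of its components is a fragment. If $b=1$, then $k=2$ by Lemma~\ref{lem:cliques}, and $G$ is a cycle on at least six vertices. From now on let $b\geq2$.

\smallskip
\emph{A class that misses $B\times S$.} Every edge has exactly $\lambda$ common neighbors. So a vertex outside a clique of size $\lambda+2$ has at most one neighbor in it, and two such cliques share at most one vertex. As $k=2b$, a vertex lies in at most two such cliques, and therefore $s\leq2$ on $A\cup B$. There are $2b^2$ edges between $S$ and $A$, so
\begin{equation}\label{eq:size}
|A|\geq b^2>\lambda+2,
\end{equation}
with $|A|=b^2$ only if $s=2$ on $A$. In particular $A$ is not a clique, and it contains an induced path $u,y,z$. Let $R_i$ be the class of $(u,z)$, so that $i\in I$.

Take any $v\in B$ and apply Proposition~\ref{prop:key} to $u$ and $v$. If $\beta(z)<\beta(y)$, then the fragment $F_{\beta(z)}$ contains the edge $uy$ but not $z$. It gives a thick separation with a smaller side, which is excluded. Hence $\beta(z)\geq\beta(y)=1-s(v)/k$. By Lemma~\ref{lem:two}, $\alpha(z)=s(v)/k$. So $\alpha(z)+\beta(z)\geq1$, which means that $R_i(v)\cap S=\emptyset$.

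\smallskip
\emph{Both sides are line graphs.} Let $v\in B$ have a neighbor $x\in S$. By \eqref{eq:extend} there is a vertex $x'\in N(v)\cap R_i(x)$. It is not in $A$, being adjacent to $v$, and it is not in $B$ by the previous step. So $x'\in S$, and we get $s(v)=2$ and $N[v]=K_x'\cup K_{x'}'$. Thus every neighbor of $v$ in $B$ again has a neighbor in $S$. By connectivity, $s=2$ on all of $B$, and $|B|=b^2$. From $|A|\leq|B|$ and \eqref{eq:size} we get $s=2$ on $A$ as well.

The pairs $N(v)\cap S$, for $v\in B$, are distinct because $|K_x'\cap K_{x'}'|\leq1$. They are the edges of a $b$-regular graph $H_B$ on $S$, and $G$ induces the line graph of $H_B$ on $B$. Define $H_A$ in the same way. A triangle in $H_B$ would give a vertex outside some $K_x'$ with two neighbors in it. So $H_B$ is triangle-free with $2b$ vertices and $b^2$ edges, and $H_B=K_{b,b}$ by Mantel's theorem.

\smallskip
\emph{Counting quadrangles.} Call two distinct non-adjacent vertices \emph{mates} if they have at least two common neighbors. This relation is a union of classes indexed by $I$, so every vertex has the same number $m$ of mates.

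A mate of $x\in S$ has at most one neighbor in each of $K_x$ and $K_x'$, and hence exactly one in each. So it lies in $S$ and is adjacent to $x$ in $H_B$, which gives $m\leq b$. A vertex $v\in B$ has $(b-1)^2>0$ mates in $B$, namely the edges of $K_{b,b}$ disjoint from it. By Lemma~\ref{lem:two} it has $2m/k=m/b$ mates in $A$. This number is a positive integer, so $m=b$ and
$$(b-1)^2+1\leq b.$$
Therefore $b=2$ and $H_B=C_4$. Each $v\in B$ shares both of its neighbors in $S$ with its mate in $A$, so $H_A=H_B$. Thus $G$ is the line graph of the cube $C_4\,\square\,K_2$.
\end{proof}

The only distance-regular graphs on this list are the cycles, so Theorems~\ref{thm:main} and~\ref{thm:class} together contain the theorem of Brouwer--Koolen.

\section{Directed Graphs in Commutative Schemes}

For a directed graph, let $N[F]$ consist of $F$ and its out-neighbors. Fragments, atoms and minimum separations $(A,S,B)$ are defined as in \S 3.1, so there is no arc from $A$ to $B$. The two sides no longer play the same role. In a commutative scheme we can exchange them by reversing all classes. The corresponding result for arc-transitive digraphs is due to Hamidoune \cite{hamidoune}.

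\begin{theorem}\label{thm:directed}
Let $G$ be a strongly connected digraph of out-degree $k$ whose arc set is a union of non-diagonal classes of a commutative association scheme. Suppose that the arc set is a single class, or that the scheme is primitive. Then
$$|N[F]|\geq\min\{n,\ |F|+k\}\qquad\text{for every nonempty $F\subseteq V$.}$$
In particular, $G$ stays strongly connected when fewer than $k$ vertices are removed.
\end{theorem}

\begin{proof}
We may assume that $G$ is not complete. Let $(A,S,B)$ be a minimum separation in which $A$ is an atom. For $u\in A$, $v\in B$ and $x\in R_i(u)$, replace Definition~\ref{def:move} by
$$\alpha(x)=\frac{|R_{i^*}(v)\cap A|}{k_i},\qquad\beta(x)=\frac{|R_{i^*}(v)\cap B|}{k_i}.$$
As before, $\beta(u)=1$ and $\sum_x\alpha(x)=|A|$. Let $(y,x)\in R_e$ be an arc, with $y\in R_j(u)$ and $x\in R_i(u)$. Commutativity gives $p_{j^*e^*}^{i^*}=p_{ej}^i=p_{je}^i>0$. So the arcs of $R_e$ from $R_{i^*}(v)$ to $R_{j^*}(v)$ form a nonempty biregular family. None of them leads from $A$ to $B$, and as in Lemma~\ref{lem:move} we obtain $\alpha(x)+\beta(y)\leq1$.

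The proof of \eqref{eq:delta} now applies, with the maximum in \eqref{eq:upper} taken over those $y\in A$ that equal $x$ or have an arc to $x$. Hence $\Delta(u,v)\geq0$. Since $[B,A]_{i^*}=[A,B]_i$ and $[B,B]_{i^*}=[B,B]_i$, the sum \eqref{eq:sum} becomes
$$\frac1n\sum_{u,v}\Delta(u,v)=\sum_i\frac{[A,B]_i^2-[A,A]_i[B,B]_i}{|R_i|}=\operatorname{tr}(MM^\top)-\operatorname{tr}(PQ),$$
where $\left(\begin{smallmatrix}P&M\\M^\top&Q\end{smallmatrix}\right)$ is the Gram matrix of a symmetrized embedding of $(A,B)$. The algebra $\mathcal A$ is commutative and closed under transposition, so $P,Q,M$ have a common orthonormal eigenbasis over $\mathbb C$. Positivity of the Gram matrix gives $|M_h|^2\leq P_hQ_h$ for their eigenvalues on each basis vector $h$. So the sum is at most zero.

As in Proposition~\ref{prop:key}, it follows that $\beta=1$ on $A$ for all $u$ and $v$. If $A$ contained an arc of class $R_e$, then $R_{e^*}(v)\subseteq B$ for every $v\in B$, and $R_e$ would not be strongly connected. Either hypothesis rules this out. So all out-neighbors of a vertex of $A$ lie in $S$, and $|S|\geq k$.
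\end{proof}

\begin{example}
The classes $R_i=\{(x,x+i)\}$ form a primitive commutative scheme on $\mathbb Z_p$ when $p$ is prime. For this scheme, Theorem~\ref{thm:directed} is the Cauchy--Davenport inequality. \qed
\end{example}

\section{A Sum of Squares Interpretation}

We end by explaining why the argument survives the loss of the group. Suppose that the classes are the orbits of a group, let $\sigma$ be a uniformly random element, and put
$$X=|A\cap\sigma B|,\qquad X'=|B\cap\sigma A|.$$
Then $\Delta(u,v)$ is the expectation of $X'-X$ conditioned on $\sigma v=u$. Replacing $\sigma$ by $\sigma^{-1}$ exchanges $X$ and $X'$, so the sum in \eqref{eq:sum} equals
$$\mathbb E\,[X(X'-X)]=-\tfrac12\,\mathbb E\,(X-X')^2.$$
Only second moments of the permutation matrix of $\sigma$ occur here. Every coherent configuration provides a non-negative, positive semidefinite substitute for these moments, a fact that also underlies the work of Man\v{c}inska--Roberson--Varvitsiotis \cite{mrv} on relaxations of graph isomorphism. The classical argument intersects $A$ with $\sigma A$, and it needs both $A\cap\sigma A$ and $B\cap\sigma B$ to be nonempty for the same $\sigma$. Intersecting $A$ with $\sigma B$ instead requires conditioning on only one vertex at a time.

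The price is that the two sides must be interchangeable. Also, Lemma~\ref{lem:move} uses more regularity than the embeddings of \cite{gst} do. This leaves two questions open.

\begin{question}
Does Theorem~\ref{thm:directed} hold for a single directed class of a non-commutative association scheme?
\end{question}

\begin{question}
Does every connected $1$-walk regular graph of valency $k$ have vertex connectivity $k$?
\end{question}

\end{document}
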